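\documentclass[11pt]{article}
\usepackage[UKenglish]{babel}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ts}{\theta^{\star}}

\title{Limit experiments for partially observed ergodic Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the limit experiments generated by an ergodic Markov process with a smooth, dominated law when it is observed through an arbitrary measurement. No positivity of the densities and no stability of the filter is assumed. Every limit is a Gaussian shift observed modulo a finite group, and every experiment of this kind occurs. Local asymptotic normality holds if and only if revealing the first and the last hidden state changes the Fisher information by $o(n)$. When it fails, the local minimax risk is strictly smaller than the Fisher bound, and the posterior is asymptotically a finite mixture of normal laws. This happens for a smooth, exponentially mixing diffusion plus bounded noise, at a point where the Fisher information is positive.
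\end{abstract}

\section{Introduction}

We consider a Markov process that is seen only through an imperfect measurement. The leading example is an ergodic diffusion plus noise,
\begin{align}\label{eq:dpn}
\dd X_t=b(X_t,\beta)\dd t+a(X_t,\alpha)\dd w_t,\qquad Y_j=X_{jh}+\Lambda^{1/2}\varepsilon_j .
\end{align}
Favetto \cite{Fa} and Nakakita and Uchida \cite{NU} estimate its parameters from local means of the data. They let the step $h$ tend to zero, and this is what allows them to treat nonlinear state space models. In this paper the step is fixed and the measurement is arbitrary. We observe
\[
Y_j=\varphi(Z_j),\qquad j=1,\dots,n,
\]
where $(Z_j)$ is a Markov chain with kernel $P_\theta$, $\theta\in\Theta\subset\R^p$, and $\varphi$ is a known measurable map. Additive noise of any law, rounding, censoring and unobserved coordinates all fit this form.

The question is which statistical experiment a long record of $Y$ approaches near the true value $\ts$. The expected answer is a Gaussian shift governed by the Fisher information, that is, local asymptotic normality (LAN). The usual notion of efficiency for state space models rests on this answer. We show that the general answer is different. The limits of the likelihood ratio at $\ts+u/\sqrt n$ have the form
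\begin{align}\label{eq:limit}
\LL(u)=\frac1N\sum_{a=1}^N\exp\Big(u\cdot\Delta_a-\tfrac12u^T\II^+u\Big).
\end{align}
Here $(\Delta_1,\dots,\Delta_N)$ is a centred Gaussian vector whose law is invariant under a transitive permutation group, and $\II^+$ is the information rate of a statistician who is also told $Z_0$ and $Z_n$. The integer $N$ and the group depend only on the true kernel and on $\varphi$.

The likelihood theory of hidden Markov models has so far been a theory of Gaussian shift limits. Bickel and Ritov \cite{BR} proved LAN for finite hidden state spaces. Asymptotic normality of the maximum likelihood estimator was obtained in \cite{BRR,JP,DMR} under positivity conditions that make the filter forget quickly. For noncompact state spaces, the question is recorded as open in \cite{Do}, consistency is proved in \cite{DMOH}, and the argument of \cite{Fu} was called into question in \cite{Je}. The recent paper \cite{HLY} proceeds through the ergodicity of a process enlarged by the filter and its derivative. Le Cam and Yang \cite{LY} studied the preservation of LAN under loss of information for independent observations. On the probabilistic side, nondegenerate observations make the hidden chain ergodic given the data \cite{vH,TvH}, while degenerate ones may not \cite{Ka,BCL}. We know of no earlier description of the limit experiment in the degenerate case. Gaussian models observed modulo a group are familiar from orbit recovery \cite{FSWW}, where the group is part of the model. Here no symmetry is assumed.

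Our proof does not expand the observed likelihood. We draw several \emph{replicas} of the hidden path, independently given the observations, and prove a joint central limit theorem for their scores. Replicas are the relatively independent joinings of Furstenberg \cite{Fur}. The finite partition of hidden paths that they reveal is related to the classes of a Markov chain in a random environment \cite{Co} and to the class degree of a factor code \cite{AQ}. We also use the uniform integrability approach to the central limit theorem \cite{De} and a version of Nummelin's splitting \cite{Nu}.

Section 2 sets out the notation and the assumptions, and Section 3 states the results. Section 4 gives examples, including the diffusion for which LAN fails. Section 5 concludes, and Section 6 contains the proofs.

\section{Notation and assumptions}

The chain and the observations take values in standard Borel spaces, $\ts$ is an interior point of $\Theta$, and $P:=P_{\ts}$. Under $\theta$ the chain starts from $Z_0\sim\chi_\theta$. We use the following notation.
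\begin{enumerate}
\item $|v|$ is the Euclidean norm, $v^{\otimes2}:=vv^T$, and $\|\mu-\nu\|:=\sup_A|\mu(A)-\nu(A)|$.
\item $\PP$ is the law of the two-sided stationary chain with kernel $P$, and $T$ is the shift. We write $Y:=(Y_j)_{j\in\mathbf Z}$, $Y_{s:t}:=(Y_s,\dots,Y_t)$ and $Z_{\le t}:=(Z_j)_{j\le t}$, and define $Z_{\ge t}$ likewise.
\item $\LL_n(u)$ is the density, with respect to the law of $Y_{1:n}$ under $\ts$, of the absolutely continuous part of its law under $\ts+u/\sqrt n$.
\item With the score $\ell$ of (A3) below, $\ell_j:=\ell(Z_{j-1},Z_j)$, $S_n:=\ell_1+\dots+\ell_n$, $J:=\EE\ell_1^{\otimes2}$ and
\[
I_n:=\EE\big[\EE[S_n|Y_{1:n}]^{\otimes2}\big],\qquad I_n^+:=\EE\big[\EE[S_n|Z_0,Y_{1:n},Z_n]^{\otimes2}\big].
\]
Thus $I_n$ is the Fisher information of the data, with the initial law held fixed, and $I_n^+$ is the information when the two end states are revealed.
\item The model is \emph{LAN} if $\log\LL_n(u)=u\cdot\Delta_n-\frac12u^T\II u+o_P(1)$ for every $u$, for some matrix $\II$ and some statistics $\Delta_n$ that converge in law to $\mathcal N(0,\II)$.
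\item Let a finite group $K$ act orthogonally on a Euclidean space $E$, and let $B:\R^p\to E$ be linear. The \emph{orbit experiment} $\mathcal G(K,B)$ consists in observing the orbit $K\xi$ of $\xi\sim\mathcal N(Bu,\mathrm{Id})$. Its likelihood ratio is
\begin{align}\label{eq:orbit}
\frac1{|K|}\sum_{\kappa\in K}\exp\Big(\langle\kappa Bu,\xi\rangle-\tfrac12|Bu|^2\Big).
\end{align}
\end{enumerate}

The assumptions are as follows.
\begin{enumerate}
\item[(A1)] $P$ has an invariant probability $\pi$ for which the stationary chain is ergodic. Moreover $\chi_{\ts}=\pi$, and $\|\chi_\theta-\pi\|\to0$ as $\theta\to\ts$.
\item[(A2)] For some $m\ge1$, the law under $\PP$ of the triple $(Z_0,Y_{1:m-1},Z_m)$ is absolutely continuous with respect to the product of its three marginals.
\item[(A3)] Let $r_t(z,\cdot)$ and $s_t(z)$ be the density and the singular mass of $P_{\ts+t}(z,\cdot)$ with respect to $P(z,\cdot)$. There is $\ell\in L^2(\pi\otimes P;\R^p)$ such that, as $t\to0$,
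\[
\int\big(\sqrt{r_t}-1-\tfrac12t\cdot\ell\big)^2\dd(\pi\otimes P)+\int s_t\,\dd\pi=o(|t|^2).
\]
\item[(A4)] $\int\|P^j(z,\cdot)-\pi\|\,\pi(\dd z)$ decays geometrically in $j$, and $\EE|\ell_1|^q<\infty$ for some $q>2$.
\end{enumerate}

\begin{remark}
Absolute continuity with respect to any product of $\sigma$-finite measures implies absolute continuity with respect to the product of the marginals. Hence (A2) holds with $m=1$, for every $\varphi$, as soon as $P$ has a transition density. It also holds for every hidden Markov model with observation densities in which some iterate of the signal kernel has a density. All these densities may vanish on arbitrary sets. Condition (A3) is differentiability in quadratic mean of the \emph{complete} data. None of the assumptions involves the filter.
\end{remark}

\section{Main results}

\subsection{The limit experiment}

We write a $pN\times pN$ matrix $\Gamma$ in $p\times p$ blocks $\Gamma(a,b)$. It is called \emph{$K$-invariant}, for a group $K$ of permutations of $\{1,\dots,N\}$, if $\Gamma(\kappa a,\kappa b)=\Gamma(a,b)$ for all $\kappa\in K$.

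\begin{theorem}\label{thm:main}
Assume (A1)--(A3). There are an integer $N$ and a transitive group $K$ of permutations of $\{1,\dots,N\}$, both depending only on $P$, $\pi$ and $\varphi$, and a bounded sequence of $K$-invariant matrices $\Gamma_n$, with the following properties.
\begin{enumerate}
\item[(i)] The limit $\II^+:=\lim I_n^+/n$ exists, $\Gamma_n(a,a)\to\II^+$ for every $a$, and
\[
N^{-2}\sum_{a,b}\Gamma_n(a,b)-I_n/n\to0 .
\]
\item[(ii)] Along every subsequence on which $\Gamma_n\to\Gamma$, the matrix $\Gamma$ is positive semi-definite, and the finite-dimensional laws of $\LL_n$ converge to those of the process $\LL$ in \eqref{eq:limit} with $(\Delta_1,\dots,\Delta_N)\sim\mathcal N(0,\Gamma)$.
\item[(iii)] $\LL$ is the likelihood ratio of $\mathcal G(K,B)$, where $K$ permutes the factors of $E=(\R^p)^N$ and $Bu:=\Gamma^{1/2}(u,0,\dots,0)$.
\end{enumerate}
\end{theorem}

\begin{remark}
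Given the whole observed sequence, the hidden paths fall into $N$ equally likely classes, and a path never changes its class. At $\ts$ the data cannot tell the classes apart, but the classes may respond differently to a change of $\theta$. Each contributes one term to \eqref{eq:limit}. Section 4.1 shows that every orbit experiment occurs, so the description cannot be narrowed.
\end{remark}

Under geometric ergodicity there is no need to pass to subsequences.

\begin{theorem}\label{thm:conv}
Under (A1)--(A4), $\Gamma_n$ converges. In particular the Fisher information rate $\II:=\lim I_n/n$ exists, and the local experiments converge weakly to a single orbit experiment.
\end{theorem}

\subsection{Consequences for inference}

The first consequence is an exact criterion for LAN.

\begin{theorem}\label{thm:lan}
Under (A1)--(A3), the model is LAN if and only if $I_n^+-I_n=o(n)$, and its information matrix is then $\II^+$. This is the case whenever $N=1$. Moreover, $N=1$ if the law in (A2) is equivalent to the product of its marginals.
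\end{theorem}

Next we ask whether the Fisher information gives the right efficiency bound. If $\II$ is nonsingular, the local asymptotic minimax risk is
\[
\mathcal R:=\sup_{F,M}\ \lim_{n\to\infty}\ \inf_{\hat u_n}\ \max_{u\in F}\ \EE_{\ts+u/\sqrt n}\big[M\wedge|\II^{1/2}(\hat u_n-u)|^2\big].
\]
Here $F$ runs over the finite subsets of $\R^p$, $M<\infty$, and $\hat u_n$ runs over the randomised estimators based on $Y_{1:n}$. The H\'ajek--Le Cam bound for a LAN model is $\mathcal R=p$.

\begin{theorem}\label{thm:risk}
Assume (A1)--(A4), and let $\II$ be nonsingular. If the model is not LAN, then $\mathcal R<p$.
\end{theorem}

So the Fisher bound is valid exactly when the model is LAN. Otherwise it is beaten uniformly in the local parameter, which is a different matter from superefficiency at a point.

The last result replaces the Bernstein--von Mises theorem.

\begin{theorem}\label{thm:post}
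Assume (A1)--(A4). Suppose that the laws of $Y_{1:n}$ have jointly measurable densities, and that some estimator $\tilde\theta_n$ satisfies $\sup_{n,\theta}\EE_\theta|\sqrt n(\tilde\theta_n-\theta)|^{q'}<\infty$ for some $q'>p$. Let the prior density be bounded, and continuous and positive at $\ts$. Then $\II^+$ is nonsingular, and the posterior law of $\sqrt n(\theta-\ts)$ converges in distribution, for the total variation topology, to
\[
\sum_{a=1}^Nw_a\,\mathcal N\big((\II^+)^{-1}\Delta_a,(\II^+)^{-1}\big),\qquad w_a\propto\exp\big(\tfrac12\Delta_a^T(\II^+)^{-1}\Delta_a\big).
\]
\end{theorem}

\section{Examples}

\subsection{Every orbit experiment occurs}

Let $K$, $E$ and $B$ be given, and put $\ts=0$. Let $U_j$ be independent and uniform on $K$. Given these, let $V_j\sim\mathcal N(U_j^{-1}B\theta,\mathrm{Id})$ be independent. Put
\[
Z_j=(U_{j-1},U_j,V_j),\qquad Y_j=(U_{j-1}^{-1}U_j,V_j).
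\]
The stationary chain is $1$-dependent, and (A1)--(A4) hold with $m=2$. The products $U_0^{-1}U_j$ are observed and are independent of $U_0$. Averaging the complete likelihood over $U_0$ shows that $\LL_n(u)$ equals \eqref{eq:orbit} for every $n$, with $\xi=n^{-1/2}\sum_{j\le n}U_0^{-1}U_jV_j$. This vector is standard normal under $\ts$.

For instance, let $K=\{\pm1\}$ act on the second coordinate of $\R^2$, and let $Bu=(u,u)$. Then
\[
\LL(u)=\exp(u\xi_1-u^2)\cosh(u\xi_2),\qquad \II=1,\qquad \II^+=2 .
\]
The parameter is identifiable and the Fisher information is positive, but the model is not LAN. The hidden sign is the one in the classical example of an unstable filter \cite{BCL,TvH}. If $K$ is replaced by the circle group, (A2) fails and the same calculation gives a continuous mixture.

\subsection{Diffusions plus noise}

In \eqref{eq:dpn} take $Z_j=(X_{jh},Y_j)$, with $h$ fixed. If the diffusion has a positive transition density, then $P(z,\cdot)$ is equivalent to $\pi$, so $N=1$ for every law of the noise. Under (A1) and (A3) the model is therefore LAN, on a noncompact state space and without any mixing rate.

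Without this positivity the conclusion can fail. Consider a pendulum of bounded speed, with angle $X_t\in\R/2\pi\mathbf Z$ and momentum $V_t\in\R$:
\[
\dd X_t=H'(V_t)\dd t,\qquad \dd V_t=\big(\beta g'(X_t)-H'(V_t)\big)\dd t+\sqrt2\,\dd w_t ,
\]
where $H(v)=\sqrt{1+v^2}$ and $g(x)=\cos x+\cos2x$. Its invariant density is proportional to $e^{\beta g(x)-H(v)}$, and we take the process stationary. Only the axis of the pendulum is measured:
\[
Y_j=2X_{jh}+\varepsilon_j\pmod{2\pi}.
\]
The errors are i.i.d.\ with a density supported in $[-\delta,\delta]$, and $h+\delta<\pi/2$. The true value is $\beta^\star=0$.

Let $Z_j$ consist of $\varepsilon_j$ and the path of $(X,V)$ on $[(j-1)h,jh]$. Since $H''>0$, H\"ormander's condition holds and $(X,V)$ has smooth transition densities. This gives (A2) with $m=2$. The process can be steered into any open set, and $e^{H/2}$ is a Lyapunov function, so it is geometrically ergodic by the standard argument of \cite{MSH}. Girsanov's theorem gives the rest of (A1), (A3) and (A4), with $S_n=2^{-1/2}\int_0^{nh}g'(X_t)\dd w_t$.

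For bounded $f$, differentiate the stationary mean of $f(X_{jh})$ at $\beta=0$, once through the invariant density and once through Girsanov's formula. This gives
\[
\EE[f(X_{jh})(g(X_0)+S_j)]=\EE[(fg)(X_0)] ,
\]
so $\EE[f(X_{jh})S_j]\to\EE[(fg)(X_0)]$ by mixing.

Put $G_n=\sum_{j\le n}\cos Y_j$. Then $\EE[G_nS_n]/n\to\frac12\EE\cos\varepsilon_1>0$ and $\EE G_n^2=O(n)$. The Cauchy--Schwarz inequality gives $\II>0$.

Next put $\hat Y_j=X_{jh}+\varepsilon_j/2$. Consecutive values differ by less than $\pi/2$, and $2\hat Y_j=Y_j$. Hence $G_n'=\sum_{j\le n}\cos\hat Y_j$ is a function of $(Z_0,Y_{1:n})$. At $\beta=0$ a half turn of $X$ preserves both the law and $Y$, and it changes the sign of $G'_n$. So $\EE[G_n'|Y_{1:n}]=0$, and therefore
\[
\EE[G_n'S_n]^2\le(I_n^+-I_n)\,\EE[G_n'^2].
\]
Since $\EE[G_n'S_n]/n\to\frac12\EE\cos(\varepsilon_1/2)>0$ and $\EE[G_n'^2]=O(n)$, we get $\II^+>\II$. By Theorems \ref{thm:lan} and \ref{thm:risk}, this model is not LAN and its Fisher bound is not valid.

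\section{Conclusion}

For a dominated ergodic Markov model, partial observation can destroy the Gaussian shift structure in only one way, by hiding an element of a finite group. Whether this matters is decided by comparing two Fisher informations.

Three questions are left open. We do not know whether $\Gamma_n$ can fail to converge under (A1)--(A3) alone. We have not classified the limits when (A2) fails, where continuous groups appear. Finally, the kernel is fixed throughout, so our results do not cover a step $h$ that depends on $n$.

\section{Proofs}

We assume (A1)--(A3) throughout. Constants $c,C>0$ may change from line to line.

\subsection{The complete data}

Put $e_u(s):=\exp(u\cdot s-\frac12u^TJu)$. The expansion behind the next lemma is classical \cite{Ro}.

\begin{lemma}\label{lem:complete}
$\EE[\ell_j|Z_{\le j-1}]=0$, and $(|S_n|^2/n)_n$ is uniformly integrable. For every $u$,
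\[
\lim_{M\to\infty}\limsup_{n\to\infty}\EE\big|\LL_n(u)-\EE[(e_u\wedge M)(S_n/\sqrt n)|Y_{1:n}]\big|=0 .
\]
\end{lemma}

\begin{proof}
Let $t=u/\sqrt n$ and $\zeta_j=2(\sqrt{r_t}(Z_{j-1},Z_j)-1)$. By (A3), $\EE(\zeta_j-t\cdot\ell_j)^2=o(1/n)$. We also have the identity
\[
\EE[\zeta_j|Z_{j-1}]=-\tfrac14\EE[\zeta_j^2|Z_{j-1}]-s_t(Z_{j-1}).
\]
It follows that $\ell_j$ is a martingale difference. So $S_n/\sqrt n$ converges in law to $\mathcal N(0,J)$. Its covariance is $J$ for every $n$, which gives the uniform integrability. By the ergodic theorem,
\[
\sum_{j\le n}\zeta_j=t\cdot S_n-\tfrac14u^TJu+o_P(1),\qquad \sum_{j\le n}\zeta_j^2=u^TJu+o_P(1),\qquad \max_{j\le n}|\zeta_j|=o_P(1).
\]
The factor coming from the initial law tends to $1$ by (A1). Hence the complete likelihood ratio is $R_n=e_u(S_n/\sqrt n)+o_P(1)$.

Now $\EE R_n\le1$, and the limit in law of $R_n$ has mean $1$. So $(R_n)$ is uniformly integrable and $\EE R_n\to1$. Since $\LL_n(u)\ge\EE[R_n|Y_{1:n}]$ and $\EE\LL_n(u)\le1$, the difference of these two variables tends to $0$ in $L^1$. Truncating $R_n$ at $M$ completes the proof.
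\end{proof}

\subsection{Replicas and finite windows}

Let $\PP_y$ be the conditional law of the path $Z$ given $Y=y$. Under $\PP_y$ the path is still Markov, because at any time $t$ the sequence $Y$ splits into a function of $Z_{\le t}$ and a function of $Z_{\ge t}$. Define
\[
\PP^{(k)}:=\int\PP_y^{\otimes k}\,\PP(Y\in\dd y),
\]
and call the coordinates of $\mathbf Z=(Z^1,\dots,Z^k)$ replicas. They share the same observations, each has law $\PP$, and $\PP^{(k)}$ is shift invariant.

\begin{lemma}\label{lem:ac}
Each of the following laws is absolutely continuous with respect to the product of its two marginals:
\begin{enumerate}
\item[(i)] almost surely, the conditional law of $(Z_{\le0},Z_{\ge m})$ given $Y$, or given $Y_{s:t}$ with $s\le0$ and $t\ge m$;
\item[(ii)] the law of $(\mathbf Z_{\le0},\mathbf Z_{\ge m})$ under $\PP^{(k)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\PP_-$, $\lambda$ and $\PP_+$ be the laws of $Z_{\le0}$, $Y_{1:m-1}$ and $Z_{\ge m}$. By (A2) and the Markov property, the joint law of these three variables has a density $\varrho(z_0,y_{1:m-1},z_m)$ with respect to $\PP_-\otimes\lambda\otimes\PP_+$. Disintegrate $\PP_\pm=\lambda_\pm(\dd y_\pm)\PP_\pm(\cdot|y_\pm)$ over the observations on each side.

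By Bayes' formula, $Y$ has a density $\bar\varrho$ with respect to $\lambda_-\otimes\lambda\otimes\lambda_+$, and the conditional law in (i) is
\begin{align}\label{eq:bayes}
\frac{\varrho}{\bar\varrho}\ \PP_-(\cdot|y_-)\otimes\PP_+(\cdot|y_+).
\end{align}
The same calculation applies to a finite window. Consequently $(\mathbf Z_{\le0},Y_{1:m-1},\mathbf Z_{\ge m})$ has a density with respect to the product of $\lambda_-(\dd y_-)\PP_-(\cdot|y_-)^{\otimes k}$, $\lambda$ and $\lambda_+(\dd y_+)\PP_+(\cdot|y_+)^{\otimes k}$. This gives (ii).
\end{proof}

\begin{lemma}\label{lem:window}
There are numbers $\eta_r\to0$ with the following property. For all $n\ge0$ and $r\ge m$, the law of $(Y,Z_{0:n})$ is within $\eta_r$ in total variation of the law of $(Y^*,Z_{0:n})$, where $Y^*$ agrees with $Y$ on $[-r,n+r]$ and is generated elsewhere from $Y_{-r:n+r}$ by an independent randomisation. Consequently, for bounded Lipschitz $f$,
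\begin{align}\label{eq:window}
\EE[f(S_n/\sqrt n)|Y]-\EE[f(S_n/\sqrt n)|Y_{1:n}]\to0\quad\text{in }L^1 .
\end{align}
\end{lemma}

\begin{proof}
The law of $(Y_{\le-1},Z_0)$ has a density $\rho$ with respect to the product $\nu$ of the laws of $Y_{\le-m}$, $Y_{-m+1:-1}$ and $Z_0$. The martingale $\rho_r=\EE_\nu[\rho|Y_{-r:-1},Z_0]$ converges to $\rho$ in $L^1(\nu)$. Under $\rho_r\nu$, the pair $(Y_{-r:-1},Z_0)$ has its true law, and the earlier observations are drawn from their conditional law given $Y_{-r:-m}$. Attaching the future to $Z_0$ does not change the total variation distance. The same replacement can then be made to the right of $Z_n$. This proves the first assertion.

Let $F$ be a function of $Z_{0:n}$ and $G$ a function of $Y$, both bounded by $1$. The variable $(F-\EE[F|Y_{-r:n+r}])G$ has mean zero when $Y$ is replaced by $Y^*$. Hence $\EE|\EE[F|Y]-\EE[F|Y_{-r:n+r}]|\le4\eta_r$. To get \eqref{eq:window}, drop $r+1$ terms at each end of $S_n$, let $n\to\infty$, and then let $r\to\infty$.
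\end{proof}

\subsection{Classes and the group}

\begin{lemma}\label{lem:class}
There are an integer $N$ and, for almost every $y$, a partition of the path space into $N$ \emph{classes} of $\PP_y$-probability $1/N$, with the following properties.
\begin{enumerate}
\item[(i)] $T$ maps the classes of $y$ onto those of $Ty$. For every $t$, the class is $\PP_y$-almost surely a function of $Z_{\le t}$ and also a function of $Z_{\ge t}$, hence a function of $Z_t$.
\item[(ii)] The law of $(Y,Z_{\le0},Z_{\ge r})$ is within $\epsilon_r$ in total variation of the law under which $Z_{\le0}$ and $Z_{\ge r}$ are independent given $Y$ and the class, and $\epsilon_r\to0$.
\item[(iii)] Under $\PP^{(k)}$, every shift-invariant function depends only on $Y$ and the classes of the replicas. The invariant $\sigma$-field is generated by finitely many atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t-s\ge m$, let $D_{s,t}$ be the density of the law of $(Y,Z_{\le s},Z_{\ge t})$ with respect to that of $(Y,Z^1_{\le s},Z^2_{\ge t})$. It exists by Lemma \ref{lem:ac}. We regard it as a random variable under $\PP^{(2)}$. By the Markov property it depends only on $(Y,Z_s^1,Z_t^2)$.

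As $s$ decreases and $t$ increases, the $D_{s,t}$ form a reverse martingale. So they converge in $L^1$ to a limit $D$ as $s\to-\infty$ and $t\to\infty$. Since $D_{s,t}\circ T=D_{s+1,t+1}$, the limit is invariant. Therefore $\epsilon_r:=\frac12\|D_{s,s+r}-D\|_{L^1}$ does not depend on $s$ and tends to $0$.

For fixed $y$, all these functions are doubly stochastic kernels with respect to $\PP_y$. Composition of such kernels is an $L^1$ contraction in each factor. The Chapman--Kolmogorov equation says that $D_{-r,r}$ is the composition of $D_{-r,0}$ and $D_{0,r}$. Letting $r\to\infty$ shows that $D$ is idempotent.

An idempotent, measure-preserving Markov operator is an orthogonal projection of $L^2(\PP_y)$, and hence a conditional expectation onto a sub-$\sigma$-field. The measure $D\cdot\PP_y^{\otimes2}$ is carried by the pairs of paths that agree on a countable generator of this $\sigma$-field. Outside the atoms, such pairs form a $\PP_y^{\otimes2}$-null set. So the $\sigma$-field is purely atomic, and we call its atoms classes.

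The function $\omega\mapsto\int D(\omega,\omega')^2\PP_y(\dd\omega')$ is the reciprocal of the mass of the class of $\omega$. It is invariant, so by ergodicity it is a constant $N$. Thus
\[
D=N\,\one\{Z^1\text{ and }Z^2\text{ are in the same class}\}.
\]
This proves (ii). It also proves (i), because $D$ is invariant and is a function of $(Y,Z^1_{\le t},Z^2_{\ge t})$ for every $t$. The last claim in (i) is the Markov property.

An invariant function of a stationary process is almost surely a function of any half-line of coordinates. So a bounded invariant function under $\PP^{(k)}$, viewed as a function of one replica with $y$ and the other replicas fixed, is fixed by every kernel $D_{s,t}$. It is therefore fixed by $D$, which means that it is constant on classes. It follows that the conditional probability given $Y$ of an invariant event is a multiple of $N^{-k}$. This conditional probability is constant by ergodicity, and (iii) follows.
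\end{proof}

Call the atoms of the invariant $\sigma$-field of $\PP^{(2)}$ \emph{colours}. By (iii), for almost every $y$ each ordered pair of classes has a colour. The isomorphism type of this coloured graph on $N$ vertices is an invariant function of $Y$, so it is constant. Fix a representative on $\{1,\dots,N\}$, with colours $\mathcal C(a,b)$, and let $K$ be its group of colour-preserving permutations.

The isomorphism type of the graph rooted at the class of $Z$ is an invariant function of $Z$, so it is also constant. Every class has positive probability, and hence $K$ is transitive. We define
\begin{align}\label{eq:gamma}
\Gamma_n(a,b):=n^{-1}\EE^{(2)}\big[S_n^1(S_n^2)^T\,\big|\,\mathcal C(a,b)\big],
\end{align}
where $S^i_n$ is the score of the $i$th replica. This sequence is bounded and $K$-invariant. The event that two replicas are in the same class is invariant, so by transitivity it is the colour $\mathcal C(a,a)$.

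\subsection{Asymptotic normality of the replicas}

\begin{lemma}\label{lem:clt}
Let $\mathcal A$ be an atom of the invariant $\sigma$-field of $\PP^{(k)}$, and let $Q=\PP^{(k)}(\cdot|\mathcal A)$. Put $W_n=n^{-1/2}(S_n^1,\dots,S_n^k)$ and $C_n=\EE_QW_n^{\otimes2}$. Then for every $t$,
\[
\EE_Qe^{\mathrm it\cdot W_n}-e^{-t^TC_nt/2}\to0 .
\]
The diagonal blocks of $C_n$ tend to $J$. If $i\ne j$ and $(Z^i,Z^j)$ has colour $\mathcal C(a,b)$ on $\mathcal A$, then the $(i,j)$ block is $\Gamma_n(a,b)+o(1)$.
\end{lemma}

\begin{proof}
We use the following fact about an ergodic stationary law. If $F_n\circ T-F_n\to0$ in $L^1$, then
\begin{align}\label{eq:renyi}
\EE[F_nG]-\EE F_n\,\EE G\to0,
\end{align}
provided either that $(F_n)$ is bounded and $G$ is integrable, or that $(F_n)$ is uniformly integrable and $G$ is bounded. Indeed, $G$ can be replaced by any fixed ergodic average of $G$ at a cost $o(1)$, and these averages converge to $\EE G$ in $L^1$.

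Apply \eqref{eq:renyi} under $\PP$, with $F_n=(S_n^i)^{\otimes2}/n$ and $G=\PP^{(k)}(\mathcal A|Z^i)$. Apply it also on the colour $\mathcal C(a,b)$, with $F_n=S_n^i(S_n^j)^T/n$ and $G=\PP^{(k)}(\mathcal A|Z^i,Z^j)$. This gives the two assertions on $C_n$.

The law $Q$ is ergodic, and $(|W_n|^2)$ is uniformly integrable under $Q$. Since $S_n^i/n\to0$ almost surely, $\EE_QW_n=0$. By Lemma \ref{lem:ac}(ii), the conditional law under $Q$ of $\mathbf Z_{\ge m}$ given $\mathbf Z_{\le0}=x$ has a density $G_x$ with respect to its marginal law. Up to an error that vanishes in $L^1$, the variable $F_n=e^{\mathrm it\cdot W_n}$ is a function of $\mathbf Z_{\ge m}$. Applying \eqref{eq:renyi} with $G=G_x$, and then dominated convergence in $x$, we obtain
\[
\EE_Q[e^{\mathrm it\cdot W_n}|\mathbf Z_{\le0}]-\phi_n(t)\to0\quad\text{in }L^1,\qquad \phi_n(t):=\EE_Qe^{\mathrm it\cdot W_n}.
\]

Fix an integer $v$, and cut the sum into $v$ blocks of length $n'=\lfloor n/v\rfloor$ and a negligible remainder. Conditioning successively gives
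\[
\phi_n(t)-\phi_{n'}(t/\sqrt v)^v\to0 .
\]
By uniform integrability this implies $C_n-C_{n'}\to0$. Uniform integrability also gives $\phi_{n'}(t/\sqrt v)=1-t^TC_{n'}t/(2v)+o(1/v)$ as $v\to\infty$, uniformly in $n'$. Let $n\to\infty$ and then $v\to\infty$.
\end{proof}

\subsection{Proofs of results in Section 3.1}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Put $M_n=\EE[S_n|Z_0,Y_{1:n},Z_n]$. By the Markov property,
\[
\EE[S_{n+n'}|Z_0,Z_n,Z_{n+n'},Y]=M_n+M_{n'}\circ T^n ,
\]
and the two terms on the right are orthogonal. Hence $I^+_{n+n'}\le I_n^++I_{n'}^+$ as quadratic forms, and $I_n^+/n$ converges.

Apply Lemma \ref{lem:class}(ii) at both ends of $[0,n]$. The joint law of $Y$, $Z_{\le0}$, $Z_{r:n-r}$ and $Z_{\ge n}$ is then within $2\epsilon_r$ of the law under which the last three are independent given $Y$ and the class. As in the proof of \eqref{eq:window}, it follows that
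\[
\EE[f(S_n/\sqrt n)|Y,Z_{\le0},Z_{\ge n}]-\EE[f(S_n/\sqrt n)|Y,\text{class}]\to0\quad\text{in }L^1
\]
for bounded Lipschitz $f$. By the uniform integrability of $|S_n|^2/n$, both this relation and \eqref{eq:window} extend to $f(s)=s$, with convergence in $L^2$. Now $\EE[S_n|Y,Z_{\le0},Z_{\ge n}]=M_n$, and \eqref{eq:gamma} gives
\[
\Gamma_n(a,a)=\tfrac1n\EE\big[\EE[S_n|Y,\text{class}]^{\otimes2}\big],\qquad
\tfrac1{N^2}\sum_{a,b}\Gamma_n(a,b)=\tfrac1n\EE\big[\EE[S_n|Y]^{\otimes2}\big].
\]
This proves (i).

(ii) Given $Y$, the classes of $k$ replicas are independent and uniform. So their colours have the law of $(\mathcal C(a_i,a_j))_{i\ne j}$, where $a_1,\dots,a_k$ are independent and uniform on $\{1,\dots,N\}$. By Lemma \ref{lem:clt}, along the subsequence $W_n$ converges under $\PP^{(k)}$ to a mixture of centred normal laws. Given $(a_i)$, the covariance has diagonal blocks $J$ and off-diagonal blocks $\Gamma(a_i,a_j)$.

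Taking the difference of two replicas of the same class shows that $J-\II^+\ge0$. Averaging over many replicas in each class shows that $\Gamma\ge0$. So the limit is the law of $(\Delta_{a_i}+\vartheta_i)_{i\le k}$, where $\Delta\sim\mathcal N(0,\Gamma)$ and the $\vartheta_i\sim\mathcal N(0,J-\II^+)$ are independent of each other and of the rest.

Let $\mu_n$ be the conditional law of $S_n/\sqrt n$ given $Y$, and put
\[
\mu:=\frac1N\sum_a\mathcal N(\Delta_a,J-\II^+).
\]
For bounded continuous $f_1,\dots,f_k$ we have shown that
\[
\EE\prod_i\mu_n(f_i)=\EE^{(k)}\prod_if_i(S_n^i/\sqrt n)\to\EE\prod_i\mu(f_i).
\]
By the method of moments, $\mu_n\to\mu$ in distribution as random probability measures. The function $e_u\wedge M$ is bounded and Lipschitz, so Lemma \ref{lem:complete} and \eqref{eq:window} give
\begin{align}\label{eq:approx}
\lim_{M\to\infty}\limsup_{n\to\infty}\EE|\LL_n(u)-\mu_n(e_u\wedge M)|=0 .
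\end{align}
Finally $\mu(e_u\wedge M)\uparrow\mu(e_u)=\LL(u)$ as $M\to\infty$. This proves (ii). Since $\EE\LL(u)=1$, it is weak convergence of experiments.

(iii) The matrix $\Gamma^{1/2}$ commutes with the action of $K$. With $\Delta=\Gamma^{1/2}\xi$ we therefore have $\langle\kappa Bu,\xi\rangle=u\cdot\Delta_{\kappa1}$ and $|Bu|^2=u^T\II^+u$. By transitivity, \eqref{eq:orbit} equals \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
\textbf{(Step 1): reduction to a smoothing bound.} By \eqref{eq:gamma}, stationarity and the exchangeability of the replicas, it suffices to show that for every colour $\mathcal C$,
\begin{align}\label{eq:sum}
\sum_{n\ge1}\big|\EE^{(2)}[\ell_n^1(\ell_0^2)^T\one_{\mathcal C}]\big|<\infty .
\end{align}
Write $\one_{\mathcal C}$ as a function $\psi(Z^1_{\le0},Z^2_{\le0})$. Let $\nu_y$ be the law of $Z_{\le0}$ under $\PP_y$, and put
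\[
\Psi(Z)=\int\psi(Z_{\le0},\omega)\,\ell_0(\omega)\,\nu_Y(\dd\omega).
\]
The $n$th term of \eqref{eq:sum} is $|\EE[\ell_n\Psi(Z)^T]|$.

Let $\tilde Z$ agree with $Z$ up to time $n-1$ and evolve independently afterwards, and let $\tilde Y$ be its observations. Then $\EE[\ell_n\Psi(\tilde Z)^T]=0$, and $|\Psi(Z)-\Psi(\tilde Z)|\le\int|\ell_0|\,\dd|\nu_Y-\nu_{\tilde Y}|$. By H\"older's inequality, the $n$th term is at most $C(\EE\|\nu_Y-\nu_{\tilde Y}\|)^{(q-2)/(2q)}$. So it is enough to prove that
\begin{align}\label{eq:smooth}
\EE\|\nu_Y-\nu_{\tilde Y}\|\le Ce^{-c\sqrt n}.
\end{align}

\textbf{(Step 2): local rectangles.} Consider the block $[0,2L]$, with $L\ge m$, and the window $O=Y_{-r:2L+r}$. Let $F_z$ and $F'_z$ be the conditional laws of $Z_L$ given $(O,Z_0=z)$ and given $(O,Z_{2L}=z)$. By Lemma \ref{lem:ac}(i) they have densities $f_z$ and $f'_z$ with respect to the law $\gamma$ of $Z_L$ given $O$. By the Markov property, the conditional law of $(Z_0,Z_{2L})$ given $O$ has the density
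\[
d(z,z')=\int f_zf'_{z'}\,\dd\gamma\ \ge\ \Big(\int f_z\wedge f'_{z'}\,\dd\gamma\Big)^2=(1-\|F_z-F'_{z'}\|)^2
\]
with respect to the product of its marginals.

Number the classes measurably, and let $\gamma_a^y$ be the law of $Z_L$ under $\PP_y$ given the $a$th class. These $N$ laws are mutually singular, by Lemma \ref{lem:class}(i). Let $A_a^y$ be the set of $z$ for which $a$ is the unique index with $\|F_z-\gamma_a^y\|\le1/4$. Define $A_a'^y$ in the same way from $F'_z$. Then $d\ge1/4$ on $A^y_a\times A'^y_a$.

By Lemma \ref{lem:class}(ii), for large $L$ the conditional laws of $Z_L$ given $(Y,Z_0)$ and given $(Y,Z_{2L})$ are close in mean to $\gamma^Y_a$, where $a$ is the class of $Z$. By Lemma \ref{lem:window}, for large $r$ they are also close in mean to $F_{Z_0}$ and $F'_{Z_{2L}}$. So $(Z_0,Z_{2L})\in\bigcup_aA_a^Y\times A_a'^Y$ with probability as close to $1$ as we wish. By Lemma \ref{lem:window} again, this remains true with $Y^*$ in place of $Y$. By Fubini's theorem we may fix the randomisation that defines $Y^*$.

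We thus obtain $L$, $r$, a constant $C_0$, and two families $(A_a)_{a\le N}$ and $(A'_a)_{a\le N}$ of disjoint sets that depend only on $O$. They satisfy $d\ge1/4$ on each $A_a\times A_a'$, and the event
\[
\Big\{(Z_0,Z_{2L})\in\bigcup_aA_a\times A_a',\quad d(Z_0,Z_{2L})\le C_0\Big\}
\]
has probability at least $1-1/(8N)$. On this event we call the block \emph{good}.

\textbf{(Step 3): marks.} When $(Z_0,Z_{2L})\in A_a\times A'_a$, give the block a \emph{mark of type $a$} with probability $1/(4d(Z_0,Z_{2L}))$, by an independent randomisation. Given $O$ and such a mark, $Z_0$ and $Z_{2L}$ are independent, and hence so are $Z_{\le0}$ and $Z_{\ge2L}$. Conditioning on the remaining observations gives the following property.

\begin{quote}
(M) Under $\PP_y$, given a mark of type $a$, the parts of the path before and after the block are independent. The law of the part before it depends only on $a$ and on the observations up to the end of the window.
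\end{quote}
The class is a function of each of the two parts. So under $\PP_y$, a block and a type that have positive probability determine the class.

For large $n$, place $v=\lfloor\sqrt n\rfloor$ translates of the window in $[1,n-1]$, at mutual distance at least $\sqrt n/2$. On all of them $Y=\tilde Y$. Given $(Y,\tilde Y)$, draw independent marked paths $\omega\sim\PP_Y$ and $\tilde\omega\sim\PP_{\tilde Y}$. Call them \emph{linked} if some block has a mark of the same type in both. Condition on the last such block and on its type. By (M), $\omega_{\le0}$ and $\tilde\omega_{\le0}$ then have the same law. So for every bounded $f$,
\begin{align}\label{eq:link}
\EE\big[(f(\omega_{\le0})-f(\tilde\omega_{\le0}))\one\{\text{linked}\}\,\big|\,Y,\tilde Y\big]=0 .
\end{align}

\textbf{(Step 4): matching the classes.} Given $(Y,\tilde Y)$, draw marked paths $\omega^1,\dots,\omega^N$ independently from the $N$ classes of $\PP_Y$, taken in uniformly random order. Independently, draw $\tilde\omega^1,\dots,\tilde\omega^N$ from $\PP_{\tilde Y}$ in the same way. Each pair $(\omega^i,\tilde\omega^j)$ satisfies \eqref{eq:link}.

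Almost surely no path is linked to two paths of the other family. Indeed, suppose that $\tilde\omega^j$ shares one mark with $\omega^i$ and the same or a later mark with $\omega^{i'}$. Under $\PP_{\tilde Y}$, the first mark has positive conditional probability given the second. By (M) this conditional probability is the same under $\PP_Y$. So under $\PP_Y$ the two marks occur together with positive probability. They therefore determine the same class, and $i=i'$. The other case is symmetric.

Let $\mathcal E$ be the event that some block is marked in all $2N$ paths. At such a block the $N$ types within each family are distinct, because the classes are. So on $\mathcal E$ the links form a perfect matching. Summing \eqref{eq:link} over $(i,j)$ yields, for $|f|\le1$,
\[
N|\nu_Y(f)-\nu_{\tilde Y}(f)|\le4N\,\PP(\mathcal E^c|Y,\tilde Y).
\]

Each of the $2N$ paths has law $\PP$. By (A4), its $v$ windows can be coupled with independent ones outside an event of probability $Ce^{-c\sqrt n}$. By Hoeffding's inequality, it has more than $v/(4N)$ blocks that are not good with probability at most $Ce^{-c\sqrt n}$. Outside these $2N$ exceptional events, at least $v/2$ blocks are good for all the paths. Given the paths, each of these blocks is marked in all of them with probability at least $(4C_0)^{-2N}$, independently of the others. Hence $\PP(\mathcal E^c)\le Ce^{-c\sqrt n}$, which proves \eqref{eq:smooth}.
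\end{proof}

\subsection{Proofs of results in Section 3.2}

\begin{proof}[Proof of Theorem \ref{thm:lan}]
Take a subsequence on which $\Gamma_n$ converges, and put $\bar\Delta=N^{-1}\sum_a\Delta_a$. By Theorem \ref{thm:main}(i), along it
\begin{align}\label{eq:gap}
\frac{I_n^+-I_n}n\to\frac1N\sum_a\EE(\Delta_a-\bar\Delta)^{\otimes2}.
\end{align}

Suppose that $I_n^+-I_n=o(n)$. Then the $\Delta_a$ coincide on every such subsequence. So the finite-dimensional laws of $\LL_n$ converge, along the whole sequence, to those of $\exp(u\cdot\Delta_1-\frac12u^T\II^+u)$. This is LAN: take for the $i$th coordinate of $\Delta_n$ the value of $\log\LL_n$ at the $i$th unit vector, plus half the $i$th diagonal entry of $\II^+$.

Conversely, under LAN the product $\LL(u)\LL(-u)$ is deterministic. It equals
\[
e^{-u^T\II^+u}\,N^{-2}\sum_{a,b}e^{u\cdot(\Delta_a-\Delta_b)} .
\]
This is a continuous function of $\Delta$, which attains its minimum exactly when all the $u\cdot\Delta_a$ are equal. The point $0$ lies in the support of $\Delta$. So the product is deterministic only if the $u\cdot\Delta_a$ are almost surely equal. As $u$ is arbitrary, the limit in \eqref{eq:gap} vanishes.

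Finally, if $\varrho>0$ almost everywhere, then \eqref{eq:bayes} is equivalent to a product measure. An event determined both by $Z_{\le0}$ and by $Z_{\ge m}$ is then trivial under $\PP_y$. So $N=1$, by Lemma \ref{lem:class}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:risk}]
On a finite parameter set, weak convergence of experiments is convergence in Le Cam's distance, so minimax risks for bounded losses converge \cite{LC}. It therefore suffices to find an estimator in $\mathcal G(K,B)$ whose quadratic risk is uniformly below $p$.

Let $\Pi$ be the orthogonal projection onto the $K$-fixed vectors, and put $B_0=\Pi B$ and $B_1=B-B_0$. Then $B_0^T\xi=\bar\Delta$, so $B_0^TB_0=\II$. Also $B_1^TB_1=\II^+-\II$, which is nonzero by Theorem \ref{thm:lan}. After a linear change of parameter, $\II$ is the identity. The statistics
\[
x=B_0^T\xi=u+z,\qquad \tau=|\xi-\Pi\xi|=|B_1u+z'|
\]
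are functions of the orbit. Here $z$ and $z'$ are independent and standard normal, on $\R^p$ and on $\ker\Pi$ respectively. Put
\[
\psi(x)=(1+|B_1x|^2)^{1/2},\qquad G=(\tau-|B_1x|-M_0)\nabla\psi(x).
\]
Since $\nabla\psi$ is bounded and $|\tau-|B_1x||\le|z'|+|B_1z|$, we have $\sup_u\EE|G|^2<\infty$. Gaussian integration by parts gives
\[
\EE[z\cdot G]=\EE\big[(\tau-|B_1x|)\,z\cdot\nabla\psi(x)\big]-M_0\,\EE[\operatorname{tr}\nabla^2\psi(x)].
\]

The first term is bounded in $u$. Suppose that $|B_1u|\to\infty$ and $B_1u/|B_1u|\to e$. Then $\tau-|B_1x|\to e\cdot(z'-B_1z)$ and $\nabla\psi(x)\to B_1^Te$, so the first term tends to $-|B_1^Te|^2$. The unit vector $e$ lies in the range of $B_1$, so this limit is bounded away from zero. Hence the first term is at most $-c$ when $|B_1u|$ exceeds some $R_0$.

Moreover $\operatorname{tr}\nabla^2\psi(x)\ge\operatorname{tr}(B_1^TB_1)/\psi(x)^3>0$. Its mean is therefore bounded below on $\{|B_1u|\le R_0\}$. For $M_0$ large we get $\EE[z\cdot G]\le-c$ for all $u$. So for small $\epsilon>0$,
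\[
\sup_u\EE|x+\epsilon G-u|^2\le p-2c\epsilon+C\epsilon^2<p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:post}]
Suppose that $\II^+u=0$ for some $u\ne0$. Then $\LL(tu)=1$ for all $t$, so the laws of $Y_{1:n}$ under $\ts$ and $\ts+tu/\sqrt n$ merge in total variation. For large $t$ this contradicts the moment bound on $\tilde\theta_n$. So $\II^+$ is nonsingular.

Set $\LL_n(u)=0$ when $\ts+u/\sqrt n\notin\Theta$. The expectation in \eqref{eq:approx} is at most $1+\EE e_u(S_n/\sqrt n)\wedge M$, whose upper limit is at most $2$. So \eqref{eq:approx} may be integrated over a ball $\{|u|\le R\}$. The map that sends a probability measure $\mu'$ to the function $u\mapsto\mu'(e_u\wedge M)$ is continuous from the weak topology into $L^1$ of the ball. Hence $\LL_n\to\LL$ in distribution in that space.

Let $\mathcal E_n=\{\sqrt n|\tilde\theta_n-\ts|\le R/2\}$. Then $\PP(\mathcal E_n^c)\le CR^{-q'}$. For $|u|>R$ we have $\EE[\one_{\mathcal E_n}\LL_n(u)]\le\PP_{\ts+u/\sqrt n}(\mathcal E_n)\le C|u|^{-q'}$, and so
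\[
\EE\Big[\one_{\mathcal E_n}\int_{|u|>R}\LL_n(u)\,\dd u\Big]\le CR^{p-q'} .
\]
It follows that $\LL_n\to\LL$ in distribution in $L^1(\R^p)$. Multiplying by the prior density and normalising, we find that the posterior density converges in distribution to $\LL/\int\LL$. Completing the square in each term of \eqref{eq:limit} gives the stated mixture.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AQ} M. Allahbakhshi and A. Quas. Class degree and relative maximal entropy. \emph{Trans. Amer. Math. Soc.} 365 (2013), 1347--1368.
\bibitem{BCL} P. Baxendale, P. Chigansky and R. Liptser. Asymptotic stability of the Wonham filter: ergodic and nonergodic signals. \emph{SIAM J. Control Optim.} 43 (2004), 643--669.
\bibitem{BR} P. J. Bickel and Y. Ritov. Inference in hidden Markov models I: local asymptotic normality in the stationary case. \emph{Bernoulli} 2 (1996), 199--228.
\bibitem{BRR} P. J. Bickel, Y. Ritov and T. Ryd\'en. Asymptotic normality of the maximum-likelihood estimator for general hidden Markov models. \emph{Ann. Statist.} 26 (1998), 1614--1635.
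\bibitem{Co} R. Cogburn. The ergodic theory of Markov chains in random environments. \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984), 109--128.
\bibitem{De} M. Denker. Uniform integrability and the central limit theorem for strongly mixing processes. In \emph{Dependence in Probability and Statistics}, Birkh\"auser, 1986.
\bibitem{Do} R. Douc. Non singularity of the asymptotic Fisher information matrix in hidden Markov models. arXiv:math/0511631, 2005.
\bibitem{DMOH} R. Douc, E. Moulines, J. Olsson and R. van Handel. Consistency of the maximum likelihood estimator for general hidden Markov models. \emph{Ann. Statist.} 39 (2011), 474--513.
\bibitem{DMR} R. Douc, E. Moulines and T. Ryd\'en. Asymptotic properties of the maximum likelihood estimator in autoregressive models with Markov regime. \emph{Ann. Statist.} 32 (2004), 2254--2304.
\bibitem{FSWW} Z. Fan, Y. Sun, T. Wang and Y. Wu. Likelihood landscape and maximum likelihood estimation for the discrete orbit recovery model. \emph{Comm. Pure Appl. Math.} 76 (2023), 1208--1302.
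\bibitem{Fa} B. Favetto. Parameter estimation by contrast minimization for noisy observations of a diffusion process. \emph{Statistics} 48 (2014), 1344--1370.
\bibitem{Fu} C.-D. Fuh. Efficient likelihood estimation in state space models. \emph{Ann. Statist.} 34 (2006), 2026--2068.
\bibitem{Fur} H. Furstenberg. Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions. \emph{J. Analyse Math.} 31 (1977), 204--256.
\bibitem{HLY} Y. Huang, C. Li and Q. Yao. Estimation and inference for latent Markov models by Fourier recursions. arXiv:2609.07392, 2026.
\bibitem{Je} J. L. Jensen. On some problems in the article ``Efficient likelihood estimation in state space models''. \emph{Ann. Statist.} 38 (2010), 1279--1281.
\bibitem{JP} J. L. Jensen and N. V. Petersen. Asymptotic normality of the maximum likelihood estimator in state space models. \emph{Ann. Statist.} 27 (1999), 514--535.
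\bibitem{Ka} T. Kaijser. A limit theorem for partially observed Markov chains. \emph{Ann. Probab.} 3 (1975), 677--696.
\bibitem{LC} L. Le Cam. \emph{Asymptotic Methods in Statistical Decision Theory}. Springer, 1986.
\bibitem{LY} L. Le Cam and G. L. Yang. On the preservation of local asymptotic normality under information loss. \emph{Ann. Statist.} 16 (1988), 483--520.
\bibitem{MSH} J. C. Mattingly, A. M. Stuart and D. J. Higham. Ergodicity for SDEs and approximations: locally Lipschitz vector fields and degenerate noise. \emph{Stochastic Process. Appl.} 101 (2002), 185--232.
\bibitem{NU} S. H. Nakakita and M. Uchida. Inference for ergodic diffusions plus noise. arXiv:1805.11414, 2018.
\bibitem{Nu} E. Nummelin. A splitting technique for Harris recurrent Markov chains. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 309--318.
\bibitem{Ro} G. G. Roussas. \emph{Contiguity of Probability Measures}. Cambridge University Press, 1972.
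\bibitem{TvH} X. T. Tong and R. van Handel. Ergodicity and stability of the conditional distributions of nondegenerate Markov chains. \emph{Ann. Appl. Probab.} 22 (2012), 1495--1540.
\bibitem{vH} R. van Handel. The stability of conditional Markov processes and Markov chains in random environments. \emph{Ann. Probab.} 37 (2009), 1876--1925.
\end{thebibliography}

\end{document}
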